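# A short proof of local rigidity for quasi-affine actions of higher rank groups and lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fisher and Margulis proved that quasi-affine actions of higher rank semisimple Lie groups and their lattices are locally rigid. We give a short proof. It applies to $C^2$ perturbations and loses an arbitrarily small fraction of a derivative. We solve the linearized equation in $L^2$, control derivatives with an elliptic operator, and iterate. The dynamics of the perturbed action is never analysed.

## 1. Introduction

Let $J$ be a connected semisimple Lie group all of whose simple factors have real rank at least two. Let $\Gamma<J$ be a lattice, and let $G$ be $J$ or $\Gamma$.

Let $\Lambda$ be a cocompact lattice in a connected Lie group $H$. A diffeomorphism of $H/\Lambda$ is *affine* if it is the composition of a left translation with a map induced by an automorphism of $H$ preserving $\Lambda$. Let $M$ be a closed Riemannian manifold. A smooth action $\rho$ of $G$ on $X=H/\Lambda\times M$ is *quasi-affine* if it covers an affine action on $H/\Lambda$ and maps fibres isometrically to fibres.

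A $C^k$ action is a continuous homomorphism $G\to\operatorname{Diff}^k(X)$, and we use the compact-open topology on such actions. The action $\rho$ is *$C^{k,r}$ locally rigid* if every $C^k$ action $\rho'$ sufficiently $C^k$-close to $\rho$ satisfies $\rho'(g)h=h\rho(g)$ for all $g$, where $h$ is a $C^r$ diffeomorphism that tends to the identity in $C^r$ as $\rho'\to\rho$.

**Theorem 1.** *Every quasi-affine action of $J$ or $\Gamma$ is $C^{\infty,\infty}$ locally rigid. It is also $C^{k,k-\kappa}$ locally rigid for every integer $k\ge2$ and every $0<\kappa\le1$.*

### Previous results

Fisher and Margulis [FM3, Theorem 1.1] proved, for algebraic $H$, that these actions are $C^{\infty,\infty}$ and $C^{3,0}$ locally rigid. They also proved $C^{k,k-n}$ local rigidity with $n=\frac12\dim X+3$, for $k$ above a threshold depending on the action. Theorem 1 contains all three assertions.

Earlier work treated Anosov actions [Hu, KL, KS], weakly hyperbolic actions [MQ] and isometric actions [Be, FM2]. The regularity in Theorem 1 was known in the isometric case [FM2]. Later results under hyperbolicity hypotheses include [BRW, Le]. Fisher [Fi] developed a cohomological approach based on Hamilton's implicit function theorem. Fisher and Hitchman [FH] proved a relevant vanishing theorem for cocompact lattices and announced applications to local rigidity.

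The only proof of the full theorem that I know is the original one, which occupies [FM1, FM2, FM3]. It has four stages.

1. A local form of cocycle superrigidity and Hirsch–Pugh–Shub theory give a leaf conjugacy.
2. A foliated fixed point theorem gives a measurable semiconjugacy.
3. This map is shown to be a homeomorphism.
4. Smoothness is proved using nonstationary normal forms, the Bochner–Montgomery theorem, generic tori, a description of ergodic components, and elliptic regularity.

### What is new

We replace these stages by two linear statements about the unperturbed action and an elementary iteration.

* Section 3 proves that $H^1(\Gamma,\mathcal H\otimes V)=0$ when $\mathcal H$ is unitary and $V$ is a finite-dimensional representation of $J$. This includes nonuniform lattices and groups with infinite centre, which [FH] left open.
* Section 4 constructs approximate inverses $K_m$ of the coboundary operator on vector fields. Their error in $L^2$ decays exponentially in $m$, while their Sobolev norms grow only polynomially.
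* Section 5 iterates one fixed $K_m$. Interpolation gives convergence, without a Nash–Moser theorem.

Section 6 deduces the $C^\infty$ case and the case $G=J$.

Several ideas are borrowed. The passage from $H^1$ to rigidity goes back to Weil [We] and Stowe [St]; compare also [DK]. Section 3 follows the pattern of Margulis's proof of superrigidity [Ma]. Ultrapowers, averaging combined with interpolation, and the bootstrap to $C^\infty$ appear in [FM2]. Assembling leafwise regularity by elliptic theory goes back to [LMM]. Geometric series for individual components are used in [FKS], and Zariski density is used to prove smoothness of conjugacies in [GHS].

## 2. Preliminaries

Passing to the universal cover of $J$ and the preimage of $\Gamma$, we assume that $J$ is simply connected. Its centre $Z$ has finite image in every finite-dimensional representation. The letter $C$ denotes constants, and $\operatorname{poly}(n)$ denotes a quantity bounded by $C(1+n)^C$.

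### 2.1. Results used

Besides textbook Lie theory, ergodic theory and Sobolev theory, we use the following classical facts.

**(F1) Property (T)** [BHV]. The group $\Gamma$ has a finite symmetric generating set $S\ni1$, which we fix. For each orthogonal representation $\pi$ on a Hilbert space, $H^1(\Gamma,\pi)=0$. Put $B=|S|^{-1}\sum_{s\in S}\pi(s)$. There is $\theta<1$ such that all $u$ orthogonal to the invariant vectors satisfy
$$\|Bu\|\le\theta\|u\|,\qquad \|u\|\le C\max_{s\in S}\|\pi(s)u-u\|.$$

**(F2) Borel density** [Ra, Ch. V]. A matrix coefficient of a finite-dimensional representation of $J$ that vanishes on $\Gamma$ is zero. Moreover, $\Gamma$ contains an $\mathbb R$-regular element $a_0$ [Pr]. In each nontrivial irreducible finite-dimensional representation of $J$, such an element has eigenvalues of modulus $>1$ and of modulus $<1$.

**(F3) Margulis superrigidity** ([Ma, VII.5.1, VII.5.15, VII.6.16]; see [FM1] for this formulation). Every finite-dimensional real representation of $\Gamma$ has the form $\gamma\mapsto\tau(\gamma)\chi(\gamma)$. Here $\tau$ is a continuous representation of $J$, and $\chi$ is a bounded representation of $\Gamma$ commuting with $\tau(J)$.

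**(F4) Lattices are undistorted** [LMR]. The word metric of the image of $\Gamma$ in $J/Z$ is quasi-isometric to the restriction of a left-invariant Riemannian distance. (This image is a lattice and is virtually a product of irreducible higher rank lattices, to which [LMR] applies.)

**(F5)** The group $J$ has a cocompact lattice [Bo].

We use (F3) only to describe the derivative of the unperturbed action.

### 2.2. A transversality lemma

Let $(\tau,V)$ be a finite-dimensional real representation of $J$. For $a\in\Gamma$, let $V_a^-$ be the spectral subspace of $\tau(a)$ for the eigenvalues of modulus $<1$. Let $\Pi_a$ be the spectral projection for the eigenvalues of modulus $>1$.

**Lemma 2.** *Suppose $V$ has no nonzero fixed vector. There is a finite nonempty set $A\subset\Gamma$ such that, for all nonzero $\xi\in V^*$ and nonzero $v\in V$, some $a\in A$ satisfies both $\xi|_{V_a^-}\ne0$ and $\Pi_av\ne0$.*

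*Proof.* Fix $\xi$ and $v$. By (F2), the $J$-translates of $V_{a_0}^-$ span $V$, and $\ker\Pi_{a_0}$ contains no nonzero submodule. So there are $w\in V_{a_0}^-$ and $\zeta\in V^*$ such that neither of the analytic functions
$$g\mapsto\xi(\tau(g)w),\qquad g\mapsto\zeta(\Pi_{a_0}\tau(g)^{-1}v)$$
vanishes identically. Their product is a nonzero matrix coefficient, so it is nonzero at some $\gamma\in\Gamma$. Then $a=\gamma a_0\gamma^{-1}$ works for $(\xi,v)$ and for all nearby pairs. Compactness of the unit spheres finishes the proof. ∎

### 2.3. The tangent bundle

Until Section 6.2 we take $G=\Gamma$, and we write $\gamma x$ for $\rho(\gamma)x$. The action preserves the product volume on $X$.

Trivialize $T(H/\Lambda)=H/\Lambda\times\mathfrak h$ by right-invariant vector fields. The derivative of the affine action is then a homomorphism $\sigma:\Gamma\to\operatorname{Aut}(\mathfrak h)$, and
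$$\gamma(\exp(v)y)=\exp(\sigma(\gamma)v)\,\gamma y\qquad(v\in\mathfrak h,\ y\in H/\Lambda).\tag{1}$$
Write $\sigma=\tau\chi$ as in (F3). Decompose $\mathfrak h=\mathfrak z\oplus\mathfrak m$, where $\mathfrak z$ is the space of $\tau$-fixed vectors and $\mathfrak m$ is the sum of the nontrivial irreducible $\tau$-submodules. Both summands are $\sigma$-invariant.

By Lemma 2, $\mathfrak z$ is the set of vectors with bounded $\sigma(\Gamma)$-orbit. Also, $\mathfrak m_a^-$ is the set of $v$ with $\sigma(a)^nv\to0$. Hence $\mathfrak z$ and $\mathfrak z\oplus\mathfrak m_a^-$ are subalgebras. Their preimages in $TX$ are smooth integrable subbundles
$$F_0\subset F_a\subset TX.$$
The first is $\Gamma$-invariant and the second is $a$-invariant.

Let $T^v$ be the tangent bundle to the fibres $M$. The invariant filtration $0\subset T^v\subset F_0\subset TX$ has graded pieces
$$T^v,\qquad X\times\mathfrak z,\qquad X\times\mathfrak m.\tag{2}$$
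The first two have smooth invariant Euclidean metrics, and we call them *isometric*. We call the third *hyperbolic*. We will not need an invariant splitting of the filtration.

### 2.4. Cochains

For a $\Gamma$-vector bundle $E$ over $X$, let $(\pi(\gamma)u)(x)=\gamma\cdot u(\gamma^{-1}x)$ be the action on sections. We write $\|\cdot\|$ for the $L^2$ norm and $\|\cdot\|_{k,p}$ for the $W^{k,p}$ norm, also for finite tuples of sections.

A *cochain* is a tuple of sections $c=(c(s))_{s\in S}$. For a section $u$, define $du(s)=\pi(s)u-u$. For a word $w=s_1\cdots s_n$ in $S$, put
$$c(w)=\sum_{i=1}^n\pi(s_1\cdots s_{i-1})c(s_i).$$
A *relator* is a word representing $1$. Given a finite set $\mathcal R$ of relators, put $\partial c=(c(w))_{w\in\mathcal R}$. Then $\partial d=0$.

## 3. The linearized equation in $L^2$

**Theorem 3.** *Let $(\omega,\mathcal H)$ be a unitary representation of $\Gamma$, and let $V$ be a nontrivial irreducible finite-dimensional complex representation of $J$. Then $H^1(\Gamma,\mathcal H\otimes V)=0$.*

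Fix a maximal split abelian subalgebra $\mathfrak a$ of the Lie algebra $\mathfrak j$ of $J$. Fix a system of simple restricted roots and the corresponding minimal parabolic subgroup $P\supset Z$. Let $\lambda$ be the lowest restricted weight of $V$, and let $q:V\to V_\lambda$ be the projection along the other weight spaces. Then $\ker q$ is $P$-invariant, and $V_\lambda\cong V/\ker q$ is an irreducible $P$-module (apply [Kn, Theorem 5.104] to $V^*$).

The weight $-\lambda$ is dominant and nonzero. By the rank hypothesis, each simple root $\alpha$ has a neighbour $\beta$ in the Dynkin diagram. Since $\langle\alpha,\beta\rangle<0<\langle\alpha,\alpha\rangle$, no nonzero multiple of $\alpha$ is dominant. So $\lambda$ is not a multiple of $\alpha$, and therefore
$$\text{for each simple root }\alpha\text{ there is }Y\in\mathfrak a\text{ with }\alpha(Y)=0,\ \lambda(Y)<0.\tag{3}$$

Let $\mathcal F$ be the space of measurable functions $\psi:J\to V_\lambda$, modulo null sets, satisfying the following two conditions.

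**(i)** For each $x\in P$, we have $\psi(gx)=qx^{-1}\psi(g)$ for almost every $g$.

**(ii)** For each simple root $\alpha$, each $U\in\mathfrak j_\alpha\cup\mathfrak j_{-\alpha}$ and almost every $g$, the function $t\mapsto\psi(ge^{tU})$ agrees almost everywhere with a polynomial of degree $<\dim V$ with constant term $\psi(g)$.

**Lemma 4.** *The map sending $v$ to the function $g\mapsto qg^{-1}v$ is an isomorphism $V\to\mathcal F$.*

*Proof.* This map is nonzero and is equivariant for the action of $J$ on $\mathcal F$ by left translation. So it suffices to show that $\mathcal F$ is irreducible. We first show that it is finite-dimensional.

The root spaces in (ii) generate $\mathfrak j$. Hence they contain elements $U_1,\dots,U_N$ such that the map
$$(t_1,\dots,t_N)\mapsto e^{t_1U_1}\cdots e^{t_NU_N}$$
is a submersion at some point. By analyticity it is a submersion almost everywhere. It therefore sends Lebesgue measure on $[0,1]^N$ to an absolutely continuous measure $\nu$ on $J$, with compact support $\Omega$.

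There is $\epsilon>0$ such that each $V_\lambda$-valued polynomial $\varphi$ of degree $<\dim V$ satisfies $|\varphi(t)|\ge\frac12|\varphi(0)|$ on a subset of $[0,1]$ of measure at least $\epsilon$. Indeed, $\sup|\varphi'|\le C\sup|\varphi|$ on $[0,1]$, so an interval adjacent to a maximum of $|\varphi|$ will do. Applying (ii) $N$ times, with Fubini's theorem, gives
$$\nu\{x\in\Omega:|\psi(gx)|\ge2^{-N}|\psi(g)|\}\ge\epsilon^N$$
for each $\psi\in\mathcal F$ and almost every $g$. By absolute continuity, this set has Haar measure at least some $\epsilon'>0$ independent of $\psi$ and $g$.

Since $J/P$ is compact, there is a relatively compact open set $O$ with $OP=J$. Put $O'=O\Omega\supset O$. The measure of $\{g\in O':|\psi(g)|\ge T\}$ is less than $\epsilon'$ for large $T$, so $\psi$ is essentially bounded on $O$. The same lower bound on the measure gives $\|\psi\|_{L^\infty(O)}\le C\|\psi\|_{L^2(O')}$. Cover $O'$ by finitely many sets $Ox$ with $x\in P$. Then (i) gives
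$$\|\psi\|_{L^\infty(O')}\le C\|\psi\|_{L^2(O')}<\infty.$$
Consequently, any $\psi_1,\dots,\psi_n\in\mathcal F$ orthonormal in $L^2(O')$ satisfy $\sum_i|\psi_i|^2\le C^2\dim V$ almost everywhere on $O'$. Integrating bounds $n$. Restriction to $O'$ is injective by (i), so $\dim\mathcal F<\infty$.

Thus $\mathcal F$ is a finite-dimensional translation-invariant subspace of $L^2_{\rm loc}$. It is therefore a continuous representation and consists of continuous functions. By (i), evaluation at the identity is a $P$-map $\operatorname{ev}:\mathcal F\to V/\ker q$. It is nonzero, hence surjective, on each nonzero $J$-submodule.

Choose a Borel subalgebra $\mathfrak b$ of $\mathfrak j_{\mathbb C}$ inside the complexified Lie algebra of $P$, and a $\mathfrak b$-eigenvector $\xi\in(V/\ker q)^*$. Then $\xi\circ\operatorname{ev}$ is a highest weight vector of $\mathcal F^*$. It annihilates no nonzero submodule of $\mathcal F$, so it generates $\mathcal F^*$. A finite-dimensional module generated by a highest weight vector is irreducible. ∎

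*Proof of Theorem 3.* On $\mathcal H\otimes V$, write $\omega(\gamma)$ for the action on the first factor. Let $g\in J$, and other operators on $V$, act on the second factor. Thus $\pi(\gamma)=\omega(\gamma)\gamma$. Let $b$ be a cocycle:
$$b(\gamma\gamma')=b(\gamma)+\pi(\gamma)b(\gamma').$$
Since $\Gamma$ is countable, we may assume that $\mathcal H$ is separable. Let $\operatorname{dist}$ be the pullback to $J$ of a left-invariant Riemannian distance on $J/Z$.

*Step 1: growth.* For $z\in\Gamma\cap Z$ and a fixed $a\in\Gamma$, the vector
$$(\pi(a)-1)b(z)=(\pi(z)-1)b(a)$$
is bounded independently of $z$. The operator $\pi(a)-1$ commutes with $\Pi_a$ and is invertible on its range. By Lemma 2, finitely many $\Pi_a$ are jointly injective on $V$. Hence $b$ is bounded on $\Gamma\cap Z$.

By (F4), each $\gamma$ is a product of at most $C(1+\operatorname{dist}(1,\gamma))$ generators and an element of $\Gamma\cap Z$. This gives the first of the bounds
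$$\|b(\gamma)\|\le Ce^{C\operatorname{dist}(1,\gamma)},\qquad\|g\|_{V\to V}\le Ce^{C\operatorname{dist}(1,g)}.\tag{4}$$
The second holds because $Z$ has finite image.

*Step 2: limits along rays.* Fix $Y\in\mathfrak a$. The function $r(g)=\operatorname{dist}(g,\Gamma)$ descends to $\Gamma\backslash J$, and $r(ge^Y)-r(g)$ is bounded. By Birkhoff's theorem, $r(ge^{nY})/n$ converges almost everywhere. By Poincaré recurrence, the limit is zero. So for almost every $g$ we can measurably choose $\gamma_n\in\Gamma$ with $\operatorname{dist}(\gamma_n,ge^{nY})=o(n)$.

Let $q_Y$ be the spectral projection of $V$ for the negative eigenvalues of $Y$. We have
$$q_Yg^{-1}\big(b(\gamma_{n+1})-b(\gamma_n)\big)=\omega(\gamma_n)\,e^{nY}q_Y\,\big((ge^{nY})^{-1}\gamma_n\big)\,b(\gamma_n^{-1}\gamma_{n+1}).$$
The factor $e^{nY}q_Y$ decays exponentially. By (4), the last two factors have norm at most $e^{o(n)}$. Hence
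$$f_Y(g)=\lim_{n\to\infty}q_Yg^{-1}b(\gamma_n)$$
exists. The same computation shows that it does not depend on the choice of the $\gamma_n$.

Using $\gamma\gamma_n$ for the point $\gamma g$, we obtain
$$f_Y(\gamma g)=\omega(\gamma)f_Y(g)+q_Y(\gamma g)^{-1}b(\gamma).\tag{5}$$
Now suppose that $\operatorname{dist}(1,e^{-nY}xe^{nY})$ is bounded for $n\ge0$. Then the same $\gamma_n$ serve for $g$ and $gx$. Also, $x^{-1}$ preserves $\ker q_Y=\{v:\sup_{n\ge0}|e^{-nY}v|<\infty\}$. So for such $x$,
$$f_Y(gx)=q_Yx^{-1}f_Y(g).\tag{6}$$

*Step 3: the lowest weight component.* Suppose $\lambda(Y)<0$ and $\lambda(Y')<0$, so that $qq_Y=qq_{Y'}=q$. By (5), the function $\|qf_Y-qf_{Y'}\|$ descends to $\Gamma\backslash J$. By (6), right translation by $e^Y$ multiplies it by $e^{-\lambda(Y)}>1$. By recurrence it vanishes almost everywhere. Thus $f=qf_Y$ is the same, almost everywhere, for all $Y$ with $\lambda(Y)<0$.

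Take $Y$ in the open positive chamber. Then (6) applies to every $x\in P$, so $f$ satisfies (i). Take instead $Y$ as in (3). It commutes with each $U\in\mathfrak j_{\pm\alpha}$, so
$$qf_Y(ge^{tU})=qe^{-tU}f_Y(g).$$
Since $U$ acts nilpotently on $V$, the function $f$ satisfies (ii).

Apply Lemma 4 to the coordinates of $f$ in an orthonormal basis of $\mathcal H$. For almost every $g$, these coordinates equal $qg^{-1}v_i$, with fixed vectors $v_i\in V$. Among such $g$ we can choose finitely many for which the maps $qg^{-1}$ are jointly injective. Hence $\sum_i|v_i|^2<\infty$, and $f(g)=qg^{-1}w$ for some $w\in\mathcal H\otimes V$. Substituting in (5) gives
$$q(\gamma g)^{-1}\big(w-\pi(\gamma)w-b(\gamma)\big)=0\quad\text{for almost every }g.$$
Therefore $b(\gamma)=w-\pi(\gamma)w$. ∎

**Corollary 5.** *There is a finite set $\mathcal R$ of relators such that, for each bundle $E$ in (2) and each $L^2$ cochain $c$,*
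$$\inf_{u\in L^2(E)}\|c-du\|\le C\|\partial c\|.$$

*Proof.* We may treat the three bundles separately and take the union of the sets of relators. Suppose the claim fails for $E$. After scaling and subtracting coboundaries, we obtain cochains $c_n$ at distance $1$ from the image of $d$, with $\|c_n\|\le2$ and $\|c_n(w)\|\le1/n$ for all relators $w$ of length at most $n$. They define a cocycle with values in a Hilbert space ultrapower of $L^2(E)$. It is not a coboundary, since otherwise $\|c_n-du_n\|\to0$ along the ultrafilter for some sequence $u_n$.

For isometric $E$, this contradicts (F1). For hyperbolic $E$, write $\mathfrak m_{\mathbb C}=\bigoplus_iW_i\otimes V_i$, where the $V_i$ are nontrivial irreducible $J$-modules and $\chi$ acts unitarily on the multiplicity spaces $W_i$. The complexified ultrapower is $\bigoplus_i\mathcal H_i\otimes V_i$, where $\mathcal H_i$ is the ultrapower of $L^2(X,W_i)$. This contradicts Theorem 3. ∎

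We fix this set $\mathcal R$ from now on.

## 4. Approximate inverses with Sobolev bounds

**Proposition 6.** *Fix an integer $l\ge2$. There are $\theta\in(0,1)$ and linear operators $K_m:L^2(TX)^S\to L^2(TX)$, for $m\ge1$, such that*
$$\|K_mc\|_{k,p}\le\operatorname{poly}(m)\,\|c\|_{k,p}\qquad(0\le k\le l,\ 2\le p<\infty),\tag{7}$$
$$\|c-dK_mc\|\le\operatorname{poly}(m)\big(\theta^m\|c\|+\|\partial c\|\big).\tag{8}$$
*The constants may depend on $l$ and $p$.*

We first prove this with $TX$ replaced by one of the bundles $E$ in (2). Let $A$ be the set given by Lemma 2 for $\mathfrak m$. In the hyperbolic case, $\Pi_a$ is the spectral projection on $\mathfrak m$ defined in Section 2.2. In the isometric cases we put $\Pi_a=1$. In all cases $\Pi_a$ commutes with $T_a:=\pi(a^{-1})$. We may assume that $S$ was chosen to contain $A$.

### 4.1. Estimates along foliations

Fix $k$ and $p$. Let $\mathcal J_a$ be the vector bundle of $k$-jets of sections of $E$ along the leaves of $F_a$. Let $[u]_a$ be the $L^p$ norm of the leafwise $k$-jet of $u$. Define $\mathcal J_0$ and $[u]_0$ in the same way using $F_0$. Then $[u]_0\le C[u]_a\le C\|u\|_{k,p}$.

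**Lemma 7.** *There is $\vartheta\in(0,1)$ such that the following hold for $a\in A$ and $n\ge0$. If $E$ is hyperbolic, then*
$$[T_a^n\Pi_au]_a\le C\vartheta^n\|u\|_{k,p}.\tag{9}$$
*If $E$ is isometric, then*
$$[\pi(s_1\cdots s_n)u]_0\le\operatorname{poly}(n)[u]_0\qquad(s_i\in S),\tag{10}$$
$$[T_a^nu]_a\le\operatorname{poly}(n)\big([u]_0+\vartheta^n\|u\|_{k,p}\big).\tag{11}$$

*Proof.* Volume is preserved, so it suffices to bound the induced maps on jets pointwise.

We use an elementary observation. Suppose finitely many bundle automorphisms preserve a filtration, and their products of length $n$ have norm at most $\operatorname{poly}(n)\mu^n$ on the graded pieces, where $\mu>0$. Then a bound of the same form holds on the whole bundle. Indeed, each block of a product of $n$ block triangular matrices is a sum of $\operatorname{poly}(n)$ terms, each with a bounded number of off-diagonal factors.

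By this observation, words of length $n$ have norm $\operatorname{poly}(n)$ on $F_0$, and $a^n$ has norm $\operatorname{poly}(n)$ on $F_a$. Filter $\mathcal J_a$ by order of vanishing. The graded pieces are $\operatorname{Sym}^jF_a^*\otimes E$ for $0\le j\le k$, and $T_a^n$ acts on them by
$$\varphi\mapsto a^{-n}\circ\varphi\circ(Da^n)^{\otimes j}.$$
In the hyperbolic case, $a^{-n}$ contracts the range of $\Pi_a$ exponentially, and (9) follows. In the isometric case, $T_a^n$ has norm $\operatorname{poly}(n)$ on $\mathcal J_a$. The same argument applied to $\mathcal J_0$ gives (10).

For (11), consider the kernel $\mathcal N$ of the surjective restriction map $\mathcal J_a\to\mathcal J_0$. Its graded pieces are
$$\ker(\operatorname{Sym}^jF_a^*\to\operatorname{Sym}^jF_0^*)\otimes E,\qquad1\le j\le k.$$
These are equivariant quotients of $(F_a/F_0)^*\otimes\operatorname{Sym}^{j-1}F_a^*\otimes E$. Since $a^n$ contracts $F_a/F_0=X\times\mathfrak m_a^-$ exponentially, $T_a^n$ contracts $\mathcal N$ exponentially.

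Choose any splitting of the restriction map. It writes the jet of $u$ as the sum of a term of $L^p$ norm at most $C[u]_0$ and a section of $\mathcal N$ of $L^p$ norm at most $C\|u\|_{k,p}$. Applying $T_a^n$ gives (11). ∎

### 4.2. Gluing

**Lemma 8.** *There are linear operators $Q_a$, for $a\in A$, such that*
$$\sum_{a\in A}Q_a\Pi_a=1,\qquad\|Q_au\|_{k,p}\le C[u]_a\quad(0\le k\le l,\ 2\le p<\infty).$$

*Proof.* Choose a connection $\nabla$ on $E$, and finite sets $\mathcal Y_a$ of smooth sections of $F_a$ spanning $F_a$ at every point. Put
$$\Delta_a=1+\sum_{Y\in\mathcal Y_a}(\nabla_Y^l)^*\nabla_Y^l,\qquad L=\sum_{a\in A}\Pi_a^*\Delta_a\Pi_a.$$
The principal symbol of $L$ at $\xi\in T_x^*X$ is the quadratic form
$$v\mapsto\sum_{a\in A}\sum_{Y\in\mathcal Y_a}\xi(Y)^{2l}\,|\Pi_av|^2.$$
This is positive definite when $\xi\ne0$. If $\xi|_{F_0}\ne0$, then $\xi|_{F_a}\ne0$ for every $a$, and the $\Pi_a$ are jointly injective. If $\xi|_{F_0}=0$, then $\xi$ is a nonzero element of $\mathfrak m^*$, and Lemma 2 supplies a positive term.

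Thus $L$ is elliptic and formally self-adjoint. It is injective because $\langle Lu,u\rangle\ge\sum_a\|\Pi_au\|^2$. By $L^p$ elliptic theory [Ta, Ch. 13], $L:W^{k,p}\to W^{k-2l,p}$ is an isomorphism. Define
$$Q_a=L^{-1}\Pi_a^*\Delta_a.$$
The required identity is immediate. For $k\le l$, the operator $(\nabla_Y^l)^*\nabla_Y^l$ is $\nabla_Y^k$ followed by a differential operator of order $2l-k$. Hence
$$\|Q_au\|_{k,p}\le C\|\Delta_au\|_{k-2l,p}\le C\Big(\|u\|_{L^p}+\sum_{Y\in\mathcal Y_a}\|\nabla_Y^ku\|_{L^p}\Big)\le C[u]_a.\qquad∎$$

### 4.3. Proof of Proposition 6

For a bundle in (2), it suffices to prove (7) and
$$\|du-dK_mdu\|\le C\theta^m\|du\|\qquad(u\in L^2(E)).\tag{12}$$
Indeed, (7) includes the $L^2$ norm, so (8) follows by writing $c=du+(c-du)$ and using Corollary 5.

Define
$$G_{a,N}c=-\sum_{0\le n<N}T_a^n\Pi_ac(a^{-1}).$$
The sum telescopes on coboundaries:
$$G_{a,N}du=\Pi_au-T_a^N\Pi_au.$$

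*The hyperbolic case.* By (9) and Lemma 8, the operators $\sum_aQ_aG_{a,N}$ converge in operator norm on each $W^{k,p}$ as $N\to\infty$. Their limit $K$ satisfies $Kdu=\sum_aQ_a\Pi_au=u$. Take $K_m=K$.

*The isometric case.* With $B$ as in (F1), put
$$R_mc=-\frac1{|S|}\sum_{0\le n<m}\ \sum_{s\in S}B^nc(s),\qquad K_m=\sum_{a\in A}Q_a\big(G_{a,m^2}+T_a^{m^2}R_m\big).$$
Then $R_mdu=u-B^mu$, and so
$$u-K_mdu=\sum_{a\in A}Q_aT_a^{m^2}B^mu.$$
In (12) we may take $u$ orthogonal to the invariant sections. Since $T_a$ is an $L^2$ isometry, (12) follows from (F1).

For (7), note that $[G_{a,m^2}c]_a\le\operatorname{poly}(m)\|c\|_{k,p}$ by (11). By (10) we have $[R_mc]_0\le\operatorname{poly}(m)\|c\|_{k,p}$. Also $\|R_mc\|_{k,p}\le C^m\|c\|_{k,p}$, because $B$ is bounded on $W^{k,p}$. Therefore (11) gives
$$[T_a^{m^2}R_mc]_a\le\operatorname{poly}(m)\big(1+\vartheta^{m^2}C^m\big)\|c\|_{k,p}\le\operatorname{poly}(m)\|c\|_{k,p}.$$
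Lemma 8 now gives (7).

*Extensions.* It remains to show that (7) and (8) pass to the middle term of an exact sequence $0\to E'\to E\to E''\to0$ of $\Gamma$-bundles. Let $K_m'$ and $K_m''$ be operators for $E'$ and $E''$, with a common $\theta$. Choose a smooth splitting $E=E'\oplus E''$, not necessarily invariant, and denote components by primes. Put
$$\tilde c=c-dK_m''c'',\qquad K_mc=K_m''c''+K_m'\tilde c',$$
where $d$ is taken in $E$. Estimate (7) is clear.

Let $\epsilon=\theta^m\|c\|+\|\partial c\|$. The quotient map to $E''$ commutes with $d$ and $\partial$, so (8) for $E''$ gives $\|\tilde c''\|\le\operatorname{poly}(m)\epsilon$. Since $\partial\tilde c=\partial c$, it follows that
$$\|\partial\tilde c'\|\le\|\partial c\|+C\|\tilde c''\|\le\operatorname{poly}(m)\epsilon.$$
We also have $\|\tilde c'\|\le\operatorname{poly}(m)\|c\|$. By (8) for $E'$, the cochain
$$c-dK_mc=\tilde c''+(\tilde c'-dK_m'\tilde c')$$
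has norm at most $\operatorname{poly}(m)\epsilon$. Applying this twice to the filtration of $TX$ proves the proposition. ∎

## 5. The iteration

**Proposition 9.** *Let $2\le k\le l$ be integers and let $0<\kappa\le1$. Every $C^l$ action $\rho'$ of $\Gamma$ sufficiently $C^k$-close to $\rho$ is conjugate to $\rho$ by a $C^{l-\kappa}$ diffeomorphism $h$. Moreover, $h\to\mathrm{id}$ in $C^{k-\kappa}$ as $\rho'\to\rho$ in $C^k$. No bound on the $C^l$ size of $\rho'$ is required.*

*Proof.* Fix $p\ge2$ with $p>\dim X/\kappa$. By Sobolev embedding and interpolation, there is $t\in(0,1)$ such that
$$\|v\|_{C^{j-\kappa}}\le C\|v\|^t\|v\|_{j,p}^{1-t}\qquad(2\le j\le l).\tag{13}$$

*The nonlinear equation.* Fix a smooth Riemannian metric on $X$. For a small vector field $u$, put $h_u(x)=\exp_xu(x)$. Define $\beta_\gamma u$ by
$$h_{\beta_\gamma u}=\rho'(\gamma)\,h_u\,\rho(\gamma)^{-1}.$$
Explicitly,
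$$(\beta_\gamma u)(\gamma x)=\Phi_\gamma(x,u(x)),\qquad\Phi_\gamma(x,v)=\exp_{\gamma x}^{-1}\big(\rho'(\gamma)\exp_xv\big).$$
We use only finitely many $\gamma$: the generators and the prefixes of words in $\mathcal R$. For $\rho'$ near $\rho$, the corresponding maps $\Phi_\gamma$ are defined on a fixed disc bundle $\{|v|\le r_0\}$. Put $c_u(s)=\beta_su-u$. We must solve $c_u=0$.

Let $N_j=1+\max_{s\in S}\|\Phi_s\|_{C^j}$. We restrict $\rho'$ to a $C^k$ neighbourhood of $\rho$ on which $N_k$, and hence $N_1$ and $N_2$, are bounded. If $\|u\|_{C^1}\le r_0$, the usual composition estimate gives
$$\|c_u\|_{j,p}\le C(\|u\|_{j,p}+N_j)\qquad(2\le j\le l),\tag{14}$$
with $C$ independent of $\rho'$.

To check (14), work in a chart and put $U(x)=(x,u(x))$. A $j$-th derivative of $\Phi_s\circ U$ is a sum of terms $D^i\Phi_s(U)\,D^{j_1}U\cdots D^{j_i}U$ with $j_1+\dots+j_i=j$. Put $\alpha=(j-i)/(j-1)$. Since $DU$ is bounded, the Gagliardo–Nirenberg and Hölder inequalities bound the $L^p$ norm of $D^{j_1}U\cdots D^{j_i}U$ by $C\|U\|_{j,p}^\alpha$. Also $\|\Phi_s\|_{C^i}\le CN_1^\alpha N_j^{1-\alpha}$. Young's inequality bounds the term by $C(N_1\|U\|_{j,p}+N_j)$. Lower derivatives are treated in the same way.

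Next, given $\epsilon>0$, there are $r\in(0,r_0)$ and a $C^1$ neighbourhood of $\rho$ on which
$$\|c_{u+v}-c_u-dv\|\le\epsilon\|v\|,\qquad\|\partial c_u\|\le\epsilon\|c_u\|\tag{15}$$
whenever $\|u\|_{C^0}\le r$ and $\|u+v\|_{C^0}\le r$. Indeed, near the zero section the fibre derivative of $\Phi_\gamma$ is uniformly close to $D\rho(\gamma)$. The pointwise mean value theorem therefore gives
$$\|\beta_\gamma u_1-\beta_\gamma u_2-\pi(\gamma)(u_1-u_2)\|\le\epsilon'\|u_1-u_2\|$$
for $C^0$-small $u_1,u_2$, with $\epsilon'$ as small as we wish. This proves the first inequality in (15). For the second, take $s_1\cdots s_n\in\mathcal R$, put $\gamma_i=s_1\cdots s_i$, and apply the same bound to each term of
$$0=\sum_{i=1}^n\big(\beta_{\gamma_{i-1}}(\beta_{s_i}u)-\beta_{\gamma_{i-1}}u\big).$$

*Choice of constants.* By Proposition 6 and (14), there is $D=D(m)\ge2$, polynomially bounded in $m$ and independent of $\rho'$, such that
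$$\|K_mc\|\le D\|c\|,\qquad\|c-dK_mc\|\le D(\theta^m\|c\|+\|\partial c\|),$$
$$\|K_mc_u\|_{j,p}\le(D-1)(\|u\|_{j,p}+N_j)\qquad(2\le j\le l,\ \|u\|_{C^1}\le r_0).$$
Put $\eta=3D\theta^m$. Since $D$ grows only polynomially, we can fix $m$ with
$$\eta^tD^{1-t}=3^tD\theta^{mt}\le\tfrac12.$$
In particular $\eta<1$. Choose $r$ and the neighbourhood in (15) for $\epsilon=\theta^m$.

*Convergence.* Define
$$u_0=0,\qquad v_n=-K_mc_{u_n},\qquad u_{n+1}=u_n+v_n.$$
Let $\delta=\|c_{u_0}\|$, which tends to zero as $\rho'\to\rho$.

Suppose $\|u_i\|_{C^1}\le r$ for all $i\le n$. By (15) and the choice of $D$, for $i<n$ we have
$$\|c_{u_{i+1}}\|\le\|c_{u_i}-dK_mc_{u_i}\|+\theta^m\|v_i\|\le\eta\|c_{u_i}\|.$$
Hence, for $i\le n$ and $2\le j\le l$,
$$\|c_{u_i}\|\le\eta^i\delta,\qquad\|u_i\|_{j,p}+N_j\le D^iN_j.$$
So $\|v_i\|\le D\eta^i\delta$ and $\|v_i\|_{j,p}\le D^{i+1}N_j$. Now (13) gives
$$\|v_i\|_{C^{j-\kappa}}\le CD\,2^{-i}\,\delta^tN_j^{1-t}.\tag{16}$$
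Taking $j=2$ and summing gives $\|u_{n+1}\|_{C^1}\le r$, provided $\delta$ is below a threshold independent of $n$ and of the $C^l$ size of $\rho'$. By induction, (16) holds for all $i$.

Taking $j=l$ shows that $u=\sum_iv_i$ converges in $C^{l-\kappa}$. Taking $j=k$ gives $\|u\|_{C^{k-\kappa}}\le C\delta^t$. Finally $c_u=0$, so $\rho'(s)h_u=h_u\rho(s)$ for all $s\in S$. The map $h_u$ is $C^1$-close to the identity, so it is a diffeomorphism. ∎

The case $l=k$ proves the finite regularity part of Theorem 1 for lattices.

## 6. Completion of the proof

### 6.1. Smooth perturbations

Fix $k\ge2$, and let $\rho'$ be a smooth action of $\Gamma$ sufficiently $C^k$-close to $\rho$. We use Proposition 9 with $\kappa=1$. Taking $l=k+1$ gives a $C^k$ conjugacy $h_k$ that is $C^{k-1}$-close to the identity.

We claim that every $C^j$ conjugacy $h_j$, with $j\ge2$, is a $C^{j-1}$-limit of $C^{j+1}$ conjugacies. Choose smooth diffeomorphisms $g_n\to h_j$ in $C^j$. The smooth actions $g_n^{-1}\rho'g_n$ converge to $\rho$ in $C^j$. Apply Proposition 9 with $(j,j+2)$ in place of $(k,l)$. For large $n$, these actions are conjugate to $\rho$ by $C^{j+1}$ diffeomorphisms $f_n$ tending to the identity in $C^{j-1}$. The maps $g_nf_n$ prove the claim.

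Embed $X$ in a Euclidean space and fix a small $\epsilon>0$. For $j\ge k$, choose successively $C^{j+1}$ conjugacies $h_{j+1}$ with
$$\|h_{j+1}-h_j\|_{C^{j-1}}\le2^{-j}\epsilon.$$
The limit is smooth and intertwines $\rho$ and $\rho'$. It is $C^{k-1}$-close to the identity, so it is a diffeomorphism. Since $k$ is arbitrary, $\rho$ is $C^{\infty,\infty}$ locally rigid.

### 6.2. Actions of $J$

Let $\rho$ be a quasi-affine action of $J$, and let $\rho'$ be a perturbation. Choose a cocompact lattice $\Gamma<J$ by (F5). The lattice case gives a conjugacy $h$ between the restrictions to $\Gamma$, with the required regularity and size. We show that $\rho''=h^{-1}\rho'h$ equals $\rho$ on all of $J$, by a form of Mautner's argument.

The map $g\mapsto\phi_g=\rho(g)\rho''(g)^{-1}$ is continuous and factors through the compact space $J/\Gamma$. Hence all the $\phi_g$ are uniformly $C^0$-close to the identity when $\rho'$ is close to $\rho$. Also, the $C^0$ distance from $\phi_{g'g}$ to $\phi_g$ tends to zero as $g'\to1$, uniformly in $g$.

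Let $w$ lie in a root subgroup, and choose $a\in J$ with $a^nwa^{-n}\to1$. Fix $x\in X$, and put $y=\rho(w)x$ and $y'=\rho''(w)x$. For $g\in J$ and $z=\rho''(gw)x$, we have
$$\rho(g)y=\phi_{gw}(z),\qquad\rho(g)y'=\phi_g(z).$$
So $\rho(g)y$ and $\rho(g)y'$ are uniformly close for all $g$. Their distance tends to zero along $g=a^n$, since $a^nw=(a^nwa^{-n})a^n$.

The projections of $y$ and $y'$ to $H/\Lambda$ differ by $\exp v$ for a small $v\in\mathfrak h$. By (1), which also holds for $J$, the projections of $\rho(g)y$ and $\rho(g)y'$ differ by $\exp(\sigma(g)v)$. Fix $r_1>0$, depending only on $H/\Lambda$, such that $\exp v'$ moves every point by at least $|v'|/C$ whenever $|v'|\le r_1$. For $\rho'$ close enough to $\rho$, the continuous function $g\mapsto|\sigma(g)v|$ never equals $r_1$. Since $J$ is connected, it stays below $r_1$.

A vector with bounded orbit is fixed by every root subgroup, since bounded polynomials are constant. The root subgroups generate $J$, so $\sigma(g)v=v$ for all $g$. Letting $g=a^n$ and $n\to\infty$ now gives $v=0$.

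Thus $y$ and $y'$ lie in the same fibre. The action $\rho$ preserves distances within fibres, so letting $g=a^n$ again gives $y=y'$. Hence $\rho(w)=\rho''(w)$ on every root subgroup, and $\rho=\rho''$. This completes the proof of Theorem 1. ∎

**Remark.** The rank hypothesis is needed only for (F1), (F3) and Theorem 3. These three statements also hold for cocompact lattices in algebraically simply connected semisimple groups with property (T) and no compact factors [FH, Theorem 1.2 and §3.3]. The same proof therefore gives Theorem 1 for those groups and lattices, including $\mathrm{Sp}(n,1)$ for $n\ge2$ and $F_4^{-20}$.
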